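\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
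\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}

\title[Property FA for hyperbolic manifolds]
{Property FA for certain arithmetic hyperbolic manifolds of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thurston \cite{Th} found closed hyperbolic $3$-manifolds that are not Haken, so that their fundamental groups have Serre's property FA. In this paper we give closed hyperbolic $n$-manifolds with property FA, and with arbitrarily large injectivity radius, for every sufficiently large odd $n$. Their fundamental groups even fix a point in every complete CAT(0) space of dimension at most $cn^{1/4}$ on which they act. The groups are congruence lattices attached to skew-hermitian forms over a quaternion algebra. We will show that symmetric tensors with small Laplace eigenvalue generate representations of low rank at a ramified prime, and then compare this with a Bochner inequality for harmonic maps.
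\end{abstract}

\maketitle

\section{Introduction}

Let $M=\varGamma\backslash\HH^n$ be a closed orientable hyperbolic manifold. Following Serre \cite{Se}, we say that $\varGamma$ has property FA if each of its actions on a tree has a fixed point. Equivalently, $\varGamma$ is neither a nontrivial amalgam nor an HNN extension. This never happens for $n=2$. For $n=3$ it means that $M$ is not Haken, and Thurston \cite{Th} obtained infinitely many examples by Dehn filling. We are concerned with the existence of such manifolds in higher dimensions. To our knowledge no example was known for any $n\ge 4$.

Most earlier work in these dimensions produces splittings. The manifolds of Millson \cite{Mi} and of Gromov and Piatetski-Shapiro \cite{GPS} contain embedded totally geodesic hypersurfaces. The lattices defined by skew-hermitian forms over quaternion algebras have congruence subgroups with positive first Betti number (see \cite{LM}, \cite{RV}). In the other direction, reflection groups of compact simplices have property FA (see \cite{Se}, \cite{Fa}), but the proof rests on their torsion. Bergeron and Clozel \cite{BC17} showed that congruence $7$-manifolds of trialitarian type have first Betti number zero, which excludes HNN extensions but not amalgams. For lattices in other Lie groups there are fixed point theorems on trees \cite{Wa} and on complexes of higher dimension \cite{Fa}, \cite{FL}, \cite{BBBS}. They use property (T) or higher rank, and $\SO(n,1)$ has neither.

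We take a skew-hermitian form over a quaternion division algebra $D$ that defines cocompact lattices in $\SO(n,1)$, $n$ odd, and a finite place $v$ where $D$ ramifies. In Section 2 we specify a bounded subgroup $K_0$ of the group at $v$. Our main result, Theorem \ref{main}, applies to every congruence lattice whose level contains $K_0$. It states that \emph{every isometric action of such a lattice on a complete \textup{CAT(0)} space of dimension at most $cn^{1/4}$ has a fixed point}, where $c>0$ depends only on the residue field at $v$. The level away from $v$ is arbitrary. Thus for all large odd $n$ we obtain towers of closed hyperbolic $n$-manifolds with property FA whose injectivity radii tend to infinity (Corollary \ref{manifolds}).

As in the work of Gromov and Schoen \cite{GS} and Korevaar and Schoen \cite{KS}, an action without a fixed point leads to a harmonic map. Its pullback metric is a positive semidefinite tensor $S$ of small rank on $M$, and it satisfies $\|\nabla S\|^2\le 2(n-1)\|S\|^2$. We combine this with two facts about the group at $v$:
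\begin{itemize}
\item Traceless eigentensors of $\nabla^*\nabla$ with eigenvalue less than $2n-4$, respectively $3n-10$, generate representations of rank at most one, respectively two, in the sense of Howe \cite{Ho82} (Theorem \ref{spectrum}).
\item Representations of rank one have no $K_0$-fixed vector. In rank two the Fourier components of such a vector are indexed by alternating matrices of rank at most two over a finite field (Lemma \ref{characters} and Proposition \ref{lowrank}).
\end{itemize}
It follows that the inequality for $S$ is almost an equality. This controls the second and third moments of the Hecke translates of $S$, and the two turn out to be incompatible unless $S$ has large rank.

For the first fact we follow the strategy of Bergeron and Clozel \cite{BC13} and of Bergeron, Millson and M\oe glin \cite{BMM}. Like those papers we rely on Arthur's classification \cite{Ar}. The results left as hypotheses in \cite{Ar} are the subject of \cite{AGIKMS}, \cite{HD} and the work cited there.

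The sections are arranged in the following way. Section 2 defines the lattices, and Section 3 treats representations of low rank at $v$. In Section 4 we relate small eigenvalues to low rank through poles of Eisenstein series. Section 5 constructs the tensor $S$ and proves the Bochner inequality. We will establish the fixed point property in Section 6, and draw its consequences for manifolds in Section 7.

\section{Lattices attached to skew-hermitian forms}

In this section we define the lattices, together with a compact space on which both the Laplacian and a $p$-adic group act.

\subsection{The lattices}
Let $F$ be a totally real number field with adele ring $\A$. Let $D$ be a quaternion division algebra over $F$ that splits at all real places. We write $\bar z$, $\trd$ and $\Nrd$ for its main involution, reduced trace and reduced norm, and $a^*={}^t\bar a$ for matrices. Let $V$ be a nondegenerate skew-hermitian right $D$-space of dimension $m$, and let $G$ be the identity component of its isometry group. Then $G$ is a form of $\SO_{2m}$. Over a field that does not split $D$, every isometry lies in $G$. We assume that
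$$
G(F_{v_0})\simeq\SO(n,1),\qquad n=2m-1,\qquad m\ge 13,
$$
for one real place $v_0$, and that $G$ is compact at the other real places. An isotropic vector in $V$ would force real rank at least two. Hence $V$ is anisotropic and $[G]=G(F)\backslash G(\A)$ is compact.

Let $G_\infty^+$ be the identity component of $G(F\otimes\R)$. For every compact open subgroup $K\subset G(\A_f)$ the group
$$
\varGamma_K=G(F)\cap G_\infty^+K
$$
is a cocompact lattice in $\SO_0(n,1)$.

\subsection{A ramified place}
Fix a finite place $v$ at which $D$ ramifies. Let $\mathfrak o$ be the ring of integers of $F_v$, with uniformizer $\varpi$ and residue field $\F_q$. Let $\OO$ be the maximal order of $D_v$, with a uniformizer $\Pi$ such that $\Pi^2=\varpi$. Then $\OO/\Pi\OO=\F_Q$ with $Q=q^2$. Both $z\mapsto\bar z$ and $z\mapsto\Pi^{-1}z\Pi$ induce the nontrivial automorphism of $\F_Q/\F_q$, and the dual of $\OO$ under $\trd$ is $\Pi^{-1}\OO$. We fix a character $\psi$ of $\A/F$ whose component $\psi_v$ has conductor $\mathfrak o$.

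Anisotropic skew-hermitian spaces over $D_v$ have dimension at most three (see \cite[Chapter 10]{Sc}). So the Witt index $k$ of $V_v$ is at least $(m-3)/2$, and
$$
J=\lfloor (k-1)/2\rfloor\ge 2 .
$$
Choose $e_1,\dots,e_k,f_1,\dots,f_k\in V_v$ with Gram matrix $\bigl(\begin{smallmatrix}0&1_k\\-1_k&0\end{smallmatrix}\bigr)$. For $b\in\Her_k(D_v)=\{b\mid b^*=b\}$ and $a\in\GL_k(D_v)$ we define elements of $G(F_v)$ by
$$
\bn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
\bn^-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad
\bm(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix},
$$
acting trivially on the orthogonal complement of these vectors.

We denote by $K_0$ the group generated by $\bn(b)$ and $\bn^-(b)$ for $b\in\Her_k(\OO)$, and by $\bm(a)$ for the elementary matrices $a=1+zE_{ij}$ with $i\ne j$ and $z\in\OO$. It stabilizes a lattice in $V_v$, and so lies in a compact open subgroup. Let $H$ be the image of the spin group in $G(F_v)$. It is open and contains all unipotent elements, so $K_0\subset H$.

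\subsection{Tensors and Hecke translates}\label{space}
Let $K^v\subset G(\A_f^v)$ be a compact open subgroup so small that
$$
\Lambda=G(F)\cap G_\infty^+HK^v
$$
is torsion-free. We give $\M=\Lambda\backslash(\HH^n\times H)$ its natural probability measure. A tensor on $\M$ is a $\Lambda$-equivariant family of tensors on $\HH^n$ indexed by $H$. The group $H$ acts on tensors by right translation. This action commutes with $\nabla$ and with pointwise algebraic operations, and it preserves integrals.

We regard symmetric $2$-tensors as endomorphisms of the tangent spaces. Thus $\langle R,R'\rangle=\tr(R\overline{R'})$ and $|R|$ are the pointwise product and norm, while $(R,R')$ and $\|R\|$ are those of $L^2(\M)$. Let $\T$ be the Hilbert space of complex traceless symmetric $2$-tensors on $\M$.

By strong approximation for the spin group, $\Lambda$ is dense in $H$ and also in $\SO_0(n,1)$. The first density gives
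\begin{equation}\label{connected}
\M/U=\varGamma_{UK^v}\backslash\HH^n
\end{equation}
for every compact open $U\subset H$. In particular $\T$ is the Hilbert sum of the eigenspaces of $\nabla^*\nabla$. The second density shows that $H$-invariant functions on $\M$ are constant, and that $\T$ has no nonzero $H$-invariant vector.

\section{Representations of low rank}

In this section $\pi$ is a unitary representation of $H$, not necessarily irreducible.

\subsection{Alternating matrices}
We identify $T\in\Her_k(D_v)$ with the character
$$
\psi_T(b)=\psi_v\bigl(\tfrac12\trd\tr(bT)\bigr)
=\psi_v\Bigl(\sum_ib_{ii}T_{ii}+\sum_{i<j}\trd(b_{ij}T_{ji})\Bigr)
$$
of $\Her_k(D_v)$. Let $\mathcal I_r$ be the space of $\phi\in C_c^\infty(\Her_k(D_v))$ such that $\hat\phi(T)=\int\phi(b)\psi_T(b)\,db$ vanishes whenever $T$ has rank at most $r$ over $D_v$. As in \cite{Ho82}, we say that $\pi$ has \emph{rank at most $r$} if
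$$
\pi(\phi)=\int\phi(b)\pi(\bn(b))\,db=0\qquad\text{for all }\phi\in\mathcal I_r .
$$

Let $A=\Alt_k(\F_Q)$ be the space of skew-symmetric matrices with zero diagonal. If $b\in\Her_k(\Pi^{-1}\OO)$, then $b_{ii}\in\mathfrak o$ and $b_{ij}+b_{ji}=\trd(b_{ij})\in\mathfrak o$. Hence $b\mapsto b\Pi\bmod\Pi$ gives an isomorphism
$$
\Her_k(\Pi^{-1}\OO)/\Her_k(\OO)\simeq A .
$$
Through it $A$ acts on the vectors $\xi$ fixed by $\bn(\Her_k(\OO))$. We write this action as $\xi\mapsto\xi_x$, $x\in A$. The characters of $A$ are
$$
\chi_\tau(x)=\psi_v\Bigl(\varpi^{-1}\mathrm{Tr}_{\F_Q/\F_q}\sum_{i<j}x_{ij}\tau_{ji}\Bigr),\qquad\tau\in A .
$$

\begin{lemma}\label{characters}
Suppose $\pi$ has rank at most $r$. Then only characters $\chi_\tau$ with $\tau$ of rank at most $r$ occur in this action of $A$.
\end{lemma}
\begin{proof}
The projection onto the $\chi_\tau$-eigenspace is a multiple of $\pi(\phi)$, where $\phi$ equals $\overline{\chi_\tau}$ on $\Her_k(\Pi^{-1}\OO)$ and vanishes elsewhere. If $\hat\phi(T)\ne0$, then $T\in\Her_k(\Pi^{-1}\OO)$ and $\Pi T\equiv\tau\bmod\Pi$. An invertible submatrix of $\tau$ lifts to an invertible submatrix of $\Pi T$. Thus $\phi\in\mathcal I_r$ when $\tau$ has rank greater than $r$.
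\end{proof}

For $a\in\GL_k(\OO)$ we have $aba^*\Pi=a(b\Pi)(\Pi^{-1}a^*\Pi)$ and $\Pi^{-1}a^*\Pi\equiv{}^ta\bmod\Pi$. So conjugation by $\bm(a)$ induces the $\F_Q$-linear map $x\mapsto ax\,{}^ta$ of $A$. In this way elements of $K_0$ induce all of $\SL_k(\F_Q)$. For $0\le j\le J$ the latter group is transitive on the elements of $A$ of rank $2j$. We take
$$
x_j=\sum_{i=1}^j(E_{2i-1,2i}-E_{2i,2i-1})
$$
as a representative.

For $j\le J-2$ let $A_j\simeq\Alt_4(\F_Q)$ be the subspace of $A$ supported on the indices $2j+1,\dots,2j+4$. Its characters are the $\chi_\tau$ with $\tau\in A_j$. The Pfaffian $\Pf$ is a quadratic form on $A_j$ whose zeros are the matrices of rank at most two.

\begin{lemma}\label{recurrence}
Let $f$ be a function on $A$ that takes a constant value $c_i$ on the matrices of rank $2i$, for each $i\le J$. If $j\le J-2$, $\tau\in A_j$ and $\Pf(\tau)\neq0$, then one has
$$
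\sum_{y\in A_j}\overline{\chi_\tau(y)}f(x_j+y)=(c_j-c_{j+1})-Q^2(c_{j+1}-c_{j+2}).
$$
\end{lemma}
\begin{proof}
Put $\psi_0=\psi_v(\varpi^{-1}\mathrm{Tr}_{\F_Q/\F_q}(\cdot))$. Since $\Pf$ is a sum of three hyperbolic planes,
$$
\sum_{\Pf(y)=0}\overline{\chi_\tau(y)}
=\frac1Q\sum_{s\in\F_Q}\sum_{y\in A_j}\psi_0(s\Pf(y))\overline{\chi_\tau(y)}
=Q^2\sum_{s\ne0}\psi_0(-\Pf(\tau)/s)=-Q^2 .
$$
Therefore the sums of $\overline{\chi_\tau(y)}$ over the $y$ of rank $0$, $2$ and $4$ are $1$, $-Q^2-1$ and $Q^2$. The rank of $x_j+y$ is $2j$ plus that of $y$.
\end{proof}

\subsection{Matrix coefficients}
The next lemma is a variant of a standard argument with spectral measures (see \cite[Chapter V]{HT}). We use the theorem of Howe and Moore \cite{HM} in the following form: a vector fixed by a noncompact closed subgroup of $H$ is fixed by $H$.

\begin{lemma}\label{decay}
Suppose $\pi$ has no nonzero $H$-invariant vector, and let $\xi$ be a $K_0$-fixed unit vector. Then $|(\xi_{x_j},\xi)|\le2Q^{-j/2}$ for $j\le J$.
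\end{lemma}
\begin{proof}
Represent $x_j$ by the matrix $b$ whose only nonzero entries on or above the diagonal are $b_{2i-1,2i}=\Pi^{-1}$, $i\le j$. Let $w\in K_0$ send $e_{2i}$ to $f_{2i}$ and $f_{2i}$ to $-e_{2i}$ for $i\le j$, and fix the other basis vectors. Then
$$
w^{-1}\bn(b)w=\bm(a),\qquad a=1+\sum_{i\le j}\Pi^{-1}E_{2i-1,2i}\in\GL_{k-1}(D_v),
$$
and so $(\xi_{x_j},\xi)=(\pi(\bm(a))\xi,\xi)$.

The elements $\bm\bigl(\begin{smallmatrix}1_{k-1}&z\\0&1\end{smallmatrix}\bigr)$ form an abelian group, whose characters are $z\mapsto\psi_v(\trd(yz))$ for row vectors $y\in D_v^{k-1}$. Let $\mathsf E$ be the projection-valued measure of this group in $\pi$. Then $\mathsf E(\{0\})=0$ by \cite{HM}, and conjugation by $\pi(\bm(a))$ sends $\mathsf E(\Omega)$ to $\mathsf E(\Omega a^{-1})$.

Let $\Omega$ be the set of $y\ne0$ whose largest absolute value is attained at none of the coordinates $1,3,\dots,2j-1$. Scale $y$ on the left by a power of $\Pi$ to a primitive vector and reduce it modulo $\Pi$. By $K_0$-invariance the result is uniformly distributed on $\F_Q^{k-1}\setminus\{0\}$ for the measure $\|\mathsf E(\cdot)\xi\|^2$. Hence $\|\mathsf E(\Omega)\xi\|^2\le Q^{-j}$.

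The map $y\mapsto ya^{-1}$ replaces $y_{2i}$ by $y_{2i}-y_{2i-1}\Pi^{-1}$ for $i\le j$. It therefore sends every nonzero $y\notin\Omega$ into $\Omega$. This gives
$$
(\pi(\bm(a))\xi,\xi)=\bigl(\pi(\bm(a))\mathsf E(\Omega)\xi,\xi\bigr)+\bigl(\pi(\bm(a))\mathsf E(\Omega^c)\xi,\mathsf E(\Omega)\xi\bigr),
$$
and each term has absolute value at most $Q^{-j/2}$.
\end{proof}

\begin{proposition}\label{lowrank}
Suppose $\pi$ has no nonzero $H$-invariant vector.

\medskip
\noindent
{\rm (i)} If $\pi$ has rank at most one, then it has no nonzero $K_0$-fixed vector.

\medskip
\noindent
{\rm (ii)} If $\pi$ has rank at most two and $\xi$ is a $K_0$-fixed unit vector, then
$$
|(\xi_x,\xi)|\le3Q^{-2j}+2Q^{-J/2}\qquad\text{for $x\in A$ of rank $2j\le 2J$}.
$$
\end{proposition}
\begin{proof}
Let $\xi$ be a $K_0$-fixed unit vector. The value $c_j$ of $(\xi_x,\xi)$ at a matrix of rank $2j\le 2J$ depends only on $j$. No alternating matrix has rank one. So in case (i) Lemma \ref{characters} shows that $A$ fixes $\xi$. Then $c_2=1$, whereas $|c_2|\le2/Q<1$ by Lemma \ref{decay}.

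In case (ii) the function $y\mapsto(\xi_{x_j+y},\xi)$ on $A_j$ involves only characters with $\Pf(\tau)=0$. Lemma \ref{recurrence} gives $c_j-c_{j+1}=Q^{-2j}(c_0-c_1)$ for $j<J$. We sum these identities and use $|c_0-c_1|\le2$ and $|c_J|\le2Q^{-J/2}$.
\end{proof}

\section{Automorphic forms with small eigenvalues}

We will now show that an automorphic representation that is far from tempered at $v_0$ has low rank at $v$. In this section $\pi=\otimes\pi_w$ denotes an irreducible subrepresentation of $L^2([G])$.

\subsection{Arthur parameters}
Let $\sigma$ be an irreducible representation of a product of real general linear and even special orthogonal groups. In the standard representation, its Langlands parameter restricts on $\C^\times$ to a sum of characters $(z/|z|)^{l_i}(z\bar z)^{s_i}$. We set $e(\sigma)=\max_i|\mathrm{Re}\,s_i|$.

For a unitary cuspidal representation $\mu$ of $\GL_a(\A)$ we write $\mu[b]$ for the isobaric sum of the $\mu|\det|^t$ with $t=\frac{b-1}2,\frac{b-3}2,\dots,\frac{1-b}2$. One has $e(\mu_{v_0})<\frac12$ by \cite{JS}, and $e(\mu_{v_0})=0$ if $a=1$. The following consequence of \cite{Ar} is essentially contained in \cite{BC13} and \cite{BMM} (see also \cite{Shi}). We recall its derivation for our inner form.

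\begin{proposition}\label{arthur}
There is a self-dual isobaric sum $\Psi=\boxplus_i\,\mu_i[b_i]$ on $\GL_{2m}(\A)$ with the following properties.

\medskip
\noindent
{\rm (i)} $\pi$ and $\Psi$ have the same Satake parameters in $\GL_{2m}(\C)$ at almost all places.

\medskip
\noindent
{\rm (ii)} If $\eta$ is a character with $\eta^2=1$ and $\eta[b]$ occurs exactly once among the $\mu_i[b_i]$, then $b$ is odd.

\medskip
\noindent
{\rm (iii)} $e(\pi_{v_0})\le\max_i\bigl(\frac{b_i-1}2+e(\mu_{i,v_0})\bigr)$.
\end{proposition}
\begin{proof}
Let $\G$ be either $G$ or a product of quasi-split even special orthogonal groups of total degree $2m$. Its elliptic endoscopic groups $\G'$ are again such products. Let $I^\G$ be the portion of the discrete part of the trace formula that belongs to the Satake parameters and the infinitesimal character of $\pi$, both viewed in $\GL_{2m}$. Let $S^\G$ be its stable counterpart for quasi-split $\G$. By \cite[Section 3.3]{Ar},
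\begin{equation}\label{stable}
I^\G(f)=\sum_{\G'}\iota(\G,\G')S^{\G'}(f^{\G'}).
\end{equation}
If $\G$ is quasi-split, then $\G'=\G$ occurs with coefficient one and the other $\G'$ have smaller dimension.

As $G$ is anisotropic, $I^G$ is the trace on a subspace of $L^2([G])$ containing $\pi$. So $I^G\ne0$, and (\ref{stable}) implies that $I^\G\ne0$ for some quasi-split $\G$. Now $I^\G$ is a combination of characters of constituents of representations unitarily induced from the discrete spectra of Levi subgroups. These spectra are described by \cite{MW} and \cite[Theorem 1.5.2]{Ar}. A general linear factor contributes a pair $\mu[b]\boxplus\mu^\vee[b]$, and an orthogonal factor contributes summands of orthogonal type. This gives $\Psi$ with (i) and (ii). It is unique by \cite{JS}.

Let $e_0$ be the right-hand side of (iii). Call a virtual character at $v_0$ \emph{small} if all its irreducible constituents satisfy $e\le e_0$. The exponent of a standard module dominates those of its constituents (see \cite[Chapter IV]{BW}). So a virtual character is small exactly when it is a combination of standard characters with $e\le e_0$. It follows that smallness is preserved by parabolic induction. It is also preserved by endoscopic transfer of stable virtual characters, since by \cite{She} a stable standard character transfers to a combination of standard characters with the same parameter.

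The $v_0$-components of the discrete representations above are small. For the general linear factors this follows from \cite{MW}. For the orthogonal factors it is the fact that the exponents in a local Arthur packet are dominated by those of the associated Langlands parameter (see \cite[Section 2.2]{Ar}, \cite{BC13b} and \cite[Appendix]{BMM}). Thus $f_{v_0}\mapsto I^\G(f_{v_0}\otimes f^{v_0})$ is small for all quasi-split $\G$ and all $f^{v_0}$. By (\ref{stable}) and induction on the dimension the same holds for every $S^\G$, and then for $I^G$. Take $f^{v_0}$ of positive type and nonzero on $\pi^{v_0}$. Then $\pi_{v_0}$ occurs with a positive coefficient, which proves (iii).
\end{proof}

\subsection{Poles of Eisenstein series}
A pole of the standard $L$-function far to the right is the mark of a theta lift from a small group (see \cite{KR}, \cite{Ya}). We only need the resulting bound on the rank. We derive it directly, using Ikeda's computation of Fourier--Jacobi coefficients \cite{Ik} and an argument of Howe \cite{Ho81}.

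\begin{proposition}\label{pole}
Let $r\in\{0,1,2\}$. Suppose that the partial standard $L$-function $L^\Sigma(s,\pi)$ has a pole at $s=m-r$ for all large finite sets $\Sigma$ of places. Then $\pi_v|_H$ has rank at most $r$.
\end{proposition}
\begin{proof}
Let $G^\square$ be the identity component of the isometry group of the split space $V^\square=V\oplus(-V)$. We embed $G$ in it as the group acting on the first summand. Let $P^\square$ be the stabilizer of the diagonal $V^\Delta$, and put $\rho_m=m-\frac12$. Consider smooth entire sections $\Phi$ with
$$
\Phi(ph,s)=|\Nrd(p|_{V^\Delta})|^{s+\rho_m}\Phi(h,s),\qquad p\in P^\square(\A).
$$
The series $E(h,s)=\sum_{P^\square(F)\backslash G^\square(F)}\Phi(\gamma h,s)$ is indexed by the Lagrangian subspaces of $V^\square$. It converges absolutely for $\mathrm{Re}\,s>\rho_m$ and continues meromorphically (see \cite{La} for smooth sections). Put $s_0=\rho_m-r$.

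Firstly we show that certain Fourier coefficients of $E$ are holomorphic at $s_0$. Let $X\subset V^\square$ be any isotropic subspace of dimension $r+1$, and write $V^\square=X\oplus V'\oplus X^*$. Let $N_X$ be the unipotent radical of the stabilizer of $X$, with center $Z\simeq\Her_{r+1}$. Let $G'$ be the identity component of the isometry group of $V'$. A nondegenerate $\beta\in\Her_{r+1}(D)$ defines a character $\psi_\beta$ of $[Z]$. It also defines a Weil representation $\omega$ of $N_X(\A)\rtimes G'(\A)$ (see \cite{Ku}), with theta functions $\theta_\varphi$. We compute
\begin{equation}\label{FJ}
\int_{[N_X]}E(u,s)\overline{\theta_\varphi(u)}\,du .
\end{equation}

Suppose a Lagrangian meets $X$ nontrivially, say in the first vector of a basis of $X$. Then it is fixed by the elements of $Z$ supported on the first row and column. Since $\psi_\beta$ is nontrivial on them, it contributes nothing. The remaining Lagrangians form the orbit of $X^*\oplus L'$ under $N_X(F)\rtimes G'(F)$, where $L'$ is a Lagrangian of $V'$. Let $N_1\rtimes P'$ be the stabilizer, and choose $\gamma_0\in G^\square(F)$ sending $X^*\oplus L'$ to $V^\Delta$. In the Schr\"odinger model on $\mathrm{Hom}_D(L',X)(\A)$, the integral (\ref{FJ}) unfolds to $\sum_{P'(F)\backslash G'(F)}\Phi'(\gamma,s)$, where
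$$
\Phi'(h,s)=\int_{N_1(\A)\backslash N_X(\A)}\Phi(\gamma_0uh,s)\overline{\omega(uh)\varphi(0)}\,du .
$$
Here the integral over $Z(\A)$ is majorized by the Siegel intertwining integral for $X\oplus X^*$. That integral converges when $\mathrm{Re}\,s+\rho_m>2\rho_{r+1}$, and it has moderate growth in the remaining variable $x\in\mathrm{Hom}_D(L',X)(\A)$. It is then integrated against $|\omega(h)\varphi(x)|$. Hence $\Phi'$ is holomorphic and locally bounded for $\mathrm{Re}\,s>0$.

Under $p\in P'(\A)$ with $t=|\Nrd(p|_{L'})|$, the section $\Phi$ gives the factor $t^{s+\rho_m}$. The Weil representation gives $t^{r+1}$ in absolute value, and the measure gives $t^{-2(r+1)}$. Thus $|\Phi'|$ transforms by $t^{\mathrm{Re}\,s+\rho_{m-r-1}}$, and its Eisenstein series converges absolutely for
$$
\mathrm{Re}\,s>\rho_{m-r-1}=s_0-1 .
$$
So (\ref{FJ}) is holomorphic at $s_0$, for $E$ and all its right translates.

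Next let $\mathcal R$ be a right translate of a coefficient of the polar part of $E$ at $s_0$. Theta functions are dense in $L^2([N_X],\psi_\beta)$, so the $\psi_\beta$-coefficient of $\mathcal R$ vanishes for all $X$ and $\beta$. A hermitian form of rank greater than $r$ is nondegenerate on some subspace of dimension $r+1$. Therefore the Fourier expansion $\mathcal R=\sum_T\mathcal R_T$ along the unipotent radical $\Her_m$ of $P^\square$ involves only $T$ of rank at most $r$.

Let $\phi\in\mathcal I_r$ act by right convolution through the upper left block $\Her_k(D_v)$ of $\Her_m(D_v)$. At points $h$ with $h_v=1$ it multiplies $\mathcal R_T(h)$ by the value of $\hat\phi$ at a submatrix of $T$, which is zero. The group $G^\square(F)$ is dense in $G^\square(F_v)$ by the Cayley transform, so the convolution vanishes everywhere. By Witt's theorem this block is conjugate to $\bn(\Her_k(D_v))$ in $G^\square(F_v)$. We conclude that
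\begin{equation}\label{singular}
\int\phi(b)\mathcal R(h\,\bn(b))\,db=0\qquad\text{for }\phi\in\mathcal I_r,\ h\in G^\square(\A).
\end{equation}

Finally suppose that $f=\pi_v(\phi)f'\ne0$ for a smooth $f'\in\pi$ and some $\phi\in\mathcal I_r$. As $\mathcal I_r$ is stable under $b\mapsto-b$, (\ref{singular}) shows that $\int_{[G]}E(g,s)f(g)\,dg$ is holomorphic at $s_0$. Take $\Sigma$ so large that all data are unramified outside it and $f$ is not zero on $G(F_\Sigma)$. The group $G(F_\Sigma)$ embeds as an open subset of $(P^\square\backslash G^\square)(F_\Sigma)$. So we may take $\Phi$ spherical outside $\Sigma$, with any prescribed restriction $\alpha\in C_c^\infty(G(F_\Sigma))$. Since $V$ is anisotropic, every Lagrangian of $V^\square$ is the graph of an element of $G(F)$. Unfolding and the unramified doubling computation of \cite{PSR}, \cite{LR} give
$$
\int_{[G]}E(g,s)f(g)\,dg
=\frac{L^\Sigma(s+\frac12,\pi)}{\prod_{i=1}^m\zeta_F^\Sigma(2s+2i-1)}\int_{G(F_\Sigma)}\alpha(g)f(g)\,dg .
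$$
For a suitable $\alpha$ this has a pole at $s_0$, a contradiction.
\end{proof}

\begin{corollary}\label{exponent}
If $r\in\{0,1,2\}$ and $e(\pi_{v_0})>m-2-r$, then $\pi_v|_H$ has rank at most $r$.
\end{corollary}
\begin{proof}
Let $\eta[b]$ be a summand attaining the maximum in Proposition \ref{arthur} (iii). Then $b>2m-8\ge m$. So $\eta$ is a character, no other summand has the same $b$, and $\eta^2=1$ by self-duality. Hence $b$ is odd and $\frac{b-1}2>m-2-r$. That is, $b=2m-1-2r'$ with $0\le r'\le r$.

Let $\pi'$ be the twist of $\pi$ by $\eta$ composed with the spinor norm. Then $\pi'_v|_H=\pi_v|_H$ and $L^\Sigma(s,\pi')=L^\Sigma(s,\Psi\otimes\eta)$. The summand $\eta[b]$ contributes $\prod_{|t|\le m-1-r'}\zeta_F^\Sigma(s+t)$, which has a pole at $s=m-r'$. The other summands have total degree at most five, so their Euler products converge absolutely there. Now apply Proposition \ref{pole} to $\pi'$.
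\end{proof}

\subsection{Eigentensors}
We write $\T=\T_1\oplus\T_2\oplus\T_3$, according as the eigenvalue of $\nabla^*\nabla$ lies in $[0,2n-4)$, in $[2n-4,3n-10)$, or in $[3n-10,\infty)$. Each summand is stable under $H$. The last assertion of the following theorem is due to Bergeron and Clozel \cite{BC13}.

\begin{theorem}\label{spectrum}
The representation $\T_1$ has rank at most one, and $\T_2$ has rank at most two. The nonzero eigenvalues of $\nabla^*\nabla$ on functions on $\M$ are at least $n-2$.
\end{theorem}
\begin{proof}
The space $\Lambda\backslash(G_\infty^+\times H)$ is open and closed in $[G]/K^v$. We lift eigentensors to it, extend them by zero, and decompose them along the irreducible $\pi\subset L^2([G])$. This is compatible with the actions of $G_\infty^+$ and $H$.

Since $n$ is odd, $\SO(n,1)=\SO_0(n,1)\times\{\pm1\}$ has no discrete series. So $\pi_{v_0}$ is a constituent of a principal series attached to a representation $\sigma$ of $\SO(n-1)$ and a number $\nu\in\C$ with $|\mathrm{Re}\,\nu|=e(\pi_{v_0})$. Suppose it contains the traceless symmetric square of $\R^n$. By Frobenius reciprocity, $\sigma$ is then the space of harmonic polynomials of some degree $\ell\le2$. The operator $\nabla^*\nabla$ is the difference of the Casimir operators of $\SO(n)$ and $\SO_0(n,1)$. Its eigenvalue is therefore
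$$
2n-\ell(\ell+n-3)+(m-1)^2-\nu^2\ \ge\ 2+(m-1)^2-e(\pi_{v_0})^2 .
$$
We have $(m-1)^2-(m-2-r)^2=(r+1)(n-2-r)$. Thus an eigenvalue less than $2+(r+1)(n-2-r)$ forces $e(\pi_{v_0})>m-2-r$. For $r=1$ and $r=2$ these thresholds are $2n-4$ and $3n-10$, and Corollary \ref{exponent} applies.

On functions the eigenvalue is $(m-1)^2-\nu^2$. If it is less than $n-2$, the eigenspace has rank zero. It is then fixed by $\bn(\Her_k(D_v))$, hence by $H$, and so consists of constants.
\end{proof}

\section{Harmonic maps}

In this section $\varGamma\subset\SO_0(n,1)$ is any torsion-free cocompact lattice. The dimension of a CAT(0) space will mean its geometric dimension \cite{Kl}, the supremum of the topological dimensions of its compact subsets. An upper bound on it is inherited by ultralimits (see \cite[Section 2.1]{CL}).

\subsection{Pullback metrics}
Let $R$ be a bounded measurable positive semidefinite symmetric $2$-tensor on $\HH^n$. We call $R$ \emph{subharmonic} if, for every Killing field $W$, the function $R(W,W)^{1/2}$ is subharmonic as a distribution. The $L^2$-norm of a family of nonnegative subharmonic functions is subharmonic, by the mean value inequality and Minkowski's inequality. Hence sums and averages of isometric translates of subharmonic tensors are subharmonic.

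\begin{proposition}\label{pullback}
Suppose $\varGamma$ acts isometrically without a fixed point on a complete \textup{CAT(0)} space $Y$ of dimension at most $d$. Then $\HH^n$ carries a nonzero $\varGamma$-invariant subharmonic tensor $S$ of rank at most $d$ almost everywhere.
\end{proposition}
\begin{proof}
We begin with a familiar rescaling (see \cite[Section 6]{Sha}). Let $\delta(y)>0$ be the largest displacement of $y$ by a fixed finite generating set. For each $i\ge 1$ there is $y_i\in Y$ such that $\delta\ge\delta(y_i)/2$ on the ball of radius $i\delta(y_i)$ about $y_i$. Otherwise, halving $\delta$ repeatedly would give a Cauchy sequence converging to a fixed point. We replace $Y$ by an ultralimit of the pointed spaces $(\delta(y_i)^{-1}Y,y_i)$, and so may assume that $\delta\ge\frac12$.

By \cite[Theorem 2.6.4]{KS} there is a uniformly Lipschitz sequence of equivariant maps $u_i:\HH^n\to Y$ whose energies tend to the infimum. Let $u:\HH^n\to Y'$ be its ultralimit, with base points $u_i(o)$ for a fixed $o\in\HH^n$. Then $u$ is Lipschitz and equivariant. It is not constant, because $\delta\ge\frac12$.

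Let $B$ be a ball that embeds in $\varGamma\backslash\HH^n$, and let $u_i^B$ be the harmonic map on $B$ with the boundary values of $u_i$. The convexity of the energy $\mathcal E_B$ (see \cite[Section 2.2]{KS}) gives
$$
\frac12\int_B|\nabla\dist(u_i,u_i^B)|^2\le\mathcal E_B(u_i)-\mathcal E_B(u_i^B)\longrightarrow0 .
$$
So $\dist(u_i,u_i^B)\to0$ in $L^2(B)$. For $g\in\SO_0(n,1)$ the map $(u_i^B,u_i^{gB}\circ g)$ into $Y\times Y$ is harmonic, and $\dist$ is convex on $Y\times Y$. A continuous convex function of a harmonic map is subharmonic \cite{Fu}. Passing to the limit, we see that
\begin{equation}\label{translate}
x\longmapsto\dist(u(x),u(gx))\quad\text{is subharmonic.}
\end{equation}

By \cite{Ki}, $u$ has a metric differential at almost every $x$, which is a seminorm on $T_x\HH^n$. The associated normed space embeds isometrically in an ultralimit of rescalings of $Y'$. So it is CAT(0), hence Euclidean, and it has dimension at most $d$. Let $S_x$ be the square of this seminorm. Then $S$ is bounded, invariant and nonzero. For a Killing field $W$, the functions $t^{-1}\dist(u(x),u(e^{tW}x))$ are locally uniformly bounded and converge almost everywhere to $S(W,W)^{1/2}$ as $t\downarrow0$. By (\ref{translate}) the limit is subharmonic.
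\end{proof}

\subsection{A Bochner inequality}

\begin{proposition}\label{bochner}
Every $\varGamma$-invariant subharmonic tensor $R$ belongs to $W^{1,2}$, and on $\varGamma\backslash\HH^n$ one has
$$
\|\nabla R\|^2+\tfrac12\bigl\|\nabla|R|\bigr\|^2\le2(n-1)\|R\|^2 .
$$
\end{proposition}
\begin{proof}
Firstly let $R$ be smooth and subharmonic, but not necessarily invariant. Put $\Delta=-\nabla^*\nabla$ and $B=\Delta R+2(n-1)R$. Given $\xi\in T_x\HH^n$, take the Killing field with $W(x)=\xi$ and $\nabla W(x)=0$. It satisfies $\Delta W=(n-1)W$. For $\varphi=R(W,W)$ we therefore have
$$
\nabla\varphi=(\nabla R)(\xi,\xi),\qquad\Delta\varphi=B(\xi,\xi)\qquad\text{at }x .
$$
Since $\varphi^{1/2}$ is subharmonic, $B(\xi,\xi)\ge0$ and $|(\nabla R)(\xi,\xi)|^2\le2R(\xi,\xi)B(\xi,\xi)$. Apply this to an orthonormal eigenbasis $\xi_a$ of $R_x$, with eigenvalues $\lambda_a$. We get
$$
|\langle\nabla R,R\rangle|\le\sum_a\lambda_a\bigl(2\lambda_aB(\xi_a,\xi_a)\bigr)^{1/2}\le|R|\,\bigl(2\langle B,R\rangle\bigr)^{1/2}.
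$$
Thus $\frac12|\nabla|R||^2\le\langle B,R\rangle$ almost everywhere. Also $\langle\Delta R,R\rangle=\frac12\Delta|R|^2-|\nabla R|^2$. So for $0\le\chi\in C_c^\infty(\HH^n)$,
\begin{equation}\label{localbochner}
\int\chi\Bigl(|\nabla R|^2+\tfrac12\bigl|\nabla|R|\bigr|^2\Bigr)\le\int\Bigl(\tfrac12\Delta\chi+2(n-1)\chi\Bigr)|R|^2 .
\end{equation}

For a general $R$, we average the translates $g^*R$ against a smooth approximate identity on $\SO_0(n,1)$. The averages are smooth and subharmonic, and they converge to $R$ in $L^2_{\rm loc}$. By (\ref{localbochner}) they are bounded in $W^{1,2}_{\rm loc}$, and (\ref{localbochner}) passes to the limit by lower semicontinuity. Finally choose $\chi$ with $\sum_{\gamma\in\varGamma}\chi\circ\gamma=1$. The term with $\Delta\chi$ vanishes because $|R|$ is invariant.
\end{proof}

\section{The fixed point property}

We return to the lattices of Section 2, and will prove the following.

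\begin{theorem}\label{main}
There is a constant $c>0$, depending only on $q$, with the following property. Let $K\subset G(\A_f)$ be a compact open subgroup containing $K_0$. Then every isometric action of $\varGamma_K$ on a complete \textup{CAT(0)} space of dimension at most $cn^{1/4}$ has a fixed point.
\end{theorem}

Below, $C$ denotes positive constants depending only on $q$. A CAT(0) space of dimension zero is a point. So by decreasing $c$ we may assume that $n$ is large in terms of $q$. Suppose that $\varGamma_K$ acts without a fixed point in dimension $d$, where $1\le d\le n^{1/4}$. We will show that $n\le Cd^4$. Put
$$
\eps=(d/n)^{1/2},\qquad\text{so that}\quad n^{-1/2}\le\eps\le n^{-3/8}.
$$

Let $U=K\cap H$, and choose $K^v\subset K$ as in Section \ref{space}. The subgroup $\varGamma_{UK^v}$ has finite index in $\varGamma_K$. It has no fixed point, since a finite orbit of $\varGamma_K$ would have a circumcenter. Proposition \ref{pullback} and (\ref{connected}) now give a $U$-fixed, hence $K_0$-fixed, tensor $S$ on $\M$. On each copy of $\HH^n$ it is subharmonic of rank at most $d$. We normalize it by $\|S\|=1$, and set
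$$
P=S/|S|\ \text{ where }S\ne0,\qquad P=0\ \text{ elsewhere}.
$$
Let $S'$ be the orthogonal projection of $S$ to $\T_2$. Both $P$ and $S'$ are $K_0$-fixed, so $P_x$ and $S'_x$ are defined for $x\in A$.

\subsection{Second moments}

\begin{lemma}\label{second}
One has $\|P-S\|\le C\eps$ and $\|P-S'\|\le C\eps$. If $x\in A$ has rank $2j\le2J$, then the function $\langle P,P_x\rangle$ on $\M$ satisfies
$$
\bigl\|\langle P,P_x\rangle\bigr\|\le C(Q^{-2j}+\eps).
$$
\end{lemma}
\begin{proof}
The projection of $S$ to $\T_1$ is $K_0$-fixed, so it vanishes by Theorem \ref{spectrum} and Proposition \ref{lowrank} (i). For $h\in H$ put $R=S+hS$. This is a subharmonic tensor of rank at most $2d$ on one of the manifolds (\ref{connected}), and it has no component in $\T_1$. Its scalar part has squared norm $\|\tr R\|^2/n\le(2d/n)\|R\|^2$. If $R_3$ is its component in $\T_3$, then
$$
\|\nabla R\|^2\ge(2n-4)(1-2d/n)\|R\|^2+(n-6)\|R_3\|^2 .
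$$
Comparing this with Proposition \ref{bochner}, we obtain
\begin{equation}\label{nearequality}
(n-6)\|R_3\|^2+\tfrac12\bigl\|\nabla|R|\bigr\|^2\le(2+4d)\|R\|^2 .
\end{equation}
For $h=1$ we deduce $\|S-S'\|\le C\eps$.

By (\ref{nearequality}) and the last assertion of Theorem \ref{spectrum}, $|R|$ is within $C\eps$ of a constant in $L^2$. Hence it is within $C\eps$ of the constant $\|R\|$. For $h=1$ this gives $\|P-S\|\le C\eps$. For general $h$ it then shows that $|P+hP|$ is within $C\eps$ of $\|S+hS\|$. Both quantities are at most $2$, so the same holds for their squares. By polarization,
$$
\bigl\|\langle P,hP\rangle-(S,hS)\bigr\|\le C\eps .
$$
Lastly $|(S,hS)-(S',hS')|\le C\eps$. We apply Proposition \ref{lowrank} (ii) to $S'\in\T_2$, and note that $Q^{-J/2}\le C\eps$ because $J$ grows linearly with $n$.
\end{proof}

\subsection{Third moments}
Since $Q\ge4$, we can fix $\lambda\in\F_Q\setminus\{0,1\}$. We define
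$$
t(x)=\int_\M\tr(P\,P_x\,P_{\lambda x}),\qquad x\in A .
$$
The action of $\SL_k(\F_Q)$ on $A$ is $\F_Q$-linear and is induced by elements of $K_0$. Hence $t(x)$ takes a constant value $t_j$ on the matrices of rank $2j\le2J$.

\begin{lemma}\label{thirdbound}
One has $t_0\ge\frac12d^{-1/2}$, and $|t_j|\le C(Q^{-2j}+\eps)^{3/2}$ for $j\le J$.
\end{lemma}
\begin{proof}
Where $P\neq0$, it is positive semidefinite with $\tr P^2=1$ and rank at most $d$. So $\tr P^3\ge d^{-1/2}$ there. This set has measure $\|P\|^2$, which is at least $\frac12$ for large $n$.

For positive semidefinite matrices one has $|R_1^{1/2}R_2^{1/2}|^2=\langle R_1,R_2\rangle$ in the Hilbert--Schmidt norm. Therefore
\begin{align*}
|\tr(R_1R_2R_3)|&=\bigl|\tr\bigl(R_1^{1/2}R_2^{1/2}\cdot R_2^{1/2}R_3^{1/2}\cdot R_3^{1/2}R_1^{1/2}\bigr)\bigr|\\
&\le\bigl(\langle R_1,R_2\rangle\langle R_2,R_3\rangle\langle R_3,R_1\rangle\bigr)^{1/2}.
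\end{align*}
By H\"older's inequality and translation invariance,
$$
|t(x)|^2\le\bigl\|\langle P,P_x\rangle\bigr\|\,\bigl\|\langle P,P_{(\lambda-1)x}\rangle\bigr\|\,\bigl\|\langle P,P_{\lambda x}\rangle\bigr\| .
$$
The matrices $x$, $(\lambda-1)x$ and $\lambda x$ have the same rank, so Lemma \ref{second} applies.
\end{proof}

Thus $t_j$ decays like $Q^{-3j}$. The next lemma shows that the low rank of $\T_2$ allows only the slower rate $Q^{-2j}$.

\begin{lemma}\label{thirdrecurrence}
For $j\le J-2$ one has
$$
\bigl|(t_j-t_{j+1})-Q^2(t_{j+1}-t_{j+2})\bigr|\le C\eps .
$$
\end{lemma}
\begin{proof}
For $x\in A$ and $\tau\in A_j$ put
$$
P_x[\tau]=Q^{-6}\sum_{y\in A_j}\overline{\chi_\tau(y)}P_{x+y}.
$$
Then $|P_x[\tau]|\le1$ pointwise. If $\Pf(\tau)\ne0$, the same projection annihilates $S'_x$ by Theorem \ref{spectrum} and Lemma \ref{characters}. In that case $\|P_x[\tau]\|\le\|P-S'\|\le C\eps$.

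Integration over $\M$ is $H$-invariant, and $\chi_\tau(\lambda y)=\chi_{\lambda\tau}(y)$. So for $y\in A_j$,
$$
t(x_j+y)=\sum_{\tau_1+\tau_2+\tau_3=0}\chi_{\tau_2+\lambda\tau_3}(y)\int_\M\tr\bigl(P[\tau_1]\,P_{x_j}[\tau_2]\,P_{\lambda x_j}[\tau_3]\bigr).
$$
There are $Q^{12}$ terms. A term in which some $\Pf(\tau_i)\ne0$ has absolute value at most $C\eps$. In every other term the quadratic form $\Pf$ vanishes at $\tau_2$, $\tau_3$ and $\tau_2+\tau_3$. It then vanishes on their span, so $\Pf(\tau_2+\lambda\tau_3)=0$. Consequently the Fourier coefficients of $y\mapsto t(x_j+y)$ at the $\tau$ with $\Pf(\tau)\ne0$ are at most $C\eps$ in absolute value. Lemma \ref{recurrence} gives the assertion.
\end{proof}

\subsection{Comparison of the moments}
\begin{proof}[Proof of Theorem \ref{main}]
Let $j$ be the least integer with $Q^{-3j}\le\eps$. Then $j\le C\log n$, so $j+1\le J$ for large $n$. By Lemma \ref{thirdbound} both $|t_j|$ and $|t_{j+1}|$ are at most $C\eps$. Lemma \ref{thirdrecurrence} and descending induction on $i$ give
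$$
|t_i-t_{i+1}|\le C\eps\bigl(1+Q^2+\dots+Q^{2(j-i)}\bigr),\qquad0\le i\le j .
$$
Summing over $i$ and using $Q^{3(j-1)}<\eps^{-1}$, we find that
$$
\tfrac12d^{-1/2}\le t_0\le CQ^{2j}\eps\le C\eps^{1/3}=C(d/n)^{1/6}.
$$
Hence $n\le Cd^4$, as required.
\end{proof}

\section{Non-Haken manifolds}

We finish with explicit examples. Let $F=\Q$, and let $D$ be generated by $\mathbf i$ and $\mathbf j$ with $\mathbf i^2=-1$, $\mathbf j^2=3$ and $\mathbf i\mathbf j=-\mathbf j\mathbf i$. It splits over $\R$ and ramifies at $v=3$. On $V=D^m$ we take the form $\mathrm{diag}(\mathbf i,\dots,\mathbf i,\mathbf j)$. Over $\R$ the entry $\mathbf i$ corresponds to a definite binary quadratic form and $\mathbf j$ to an indefinite one, so $G(\R)\simeq\SO(2m-1,1)$.

Choose a lattice in $V$ whose completion at $3$ is stable under $K_0$. For $i\ge1$ let $K(i)$ be the principal congruence subgroup of level $5^i$ in its stabilizer in $G(\A_f)$. The groups $\varGamma_i=\varGamma_{K(i)}$ are torsion-free and normal in $\varGamma_1$, and their intersection is trivial. So the closed hyperbolic manifolds $M_i=\varGamma_i\backslash\HH^n$ form a tower whose injectivity radii tend to infinity. Let $c$ be the constant of Theorem \ref{main} for $q=3$.

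\begin{corollary}\label{manifolds}
For every sufficiently large odd $n$ and every $i\ge1$ the following hold.

\medskip
\noindent
{\rm (i)} Every subgroup of index at most $cn^{1/4}$ in $\pi_1(M_i)$ has property FA. It also fixes a point whenever it acts isometrically on a complete $\R$-tree.

\medskip
\noindent
{\rm (ii)} $M_i$ contains no embedded closed connected hypersurface that is aspherical and $\pi_1$-injective.

\medskip
\noindent
{\rm (iii)} If $N^2\le cn^{1/4}$, then every $N$-dimensional linear representation of $\pi_1(M_i)$, over any field, has finite image.
\end{corollary}
\begin{proof}
An action of a subgroup of index $l$ on a tree $Y$ induces an action of $\varGamma_i$ on $Y^l$, which has dimension at most $l$. A fixed point in $Y^l$ has a coordinate fixed by the subgroup. This proves (i).

For (ii), we pass to a cover of degree at most two in which the hypersurface $X$ becomes two-sided. By (i), $X$ separates and the resulting amalgam is trivial. So $\pi_1(X)\to\pi_1(M')$ is an isomorphism for one side $M'$. As $X$ is aspherical, $M'$ retracts onto its boundary $X$. This is impossible, because the fundamental class of $X$ vanishes in $M'$.

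For (iii), suppose the image is infinite. By Schur's theorem it contains an element $\gamma$ of infinite order. We may assume that the field is finitely generated and contains the eigenvalues of $\gamma$. If one of them is not a root of unity, then by \cite[Lemma 4.1]{Ti} it has absolute value different from $1$ in some local field containing our field. Otherwise a power of $\gamma$ is unipotent of infinite order, so the characteristic is zero and we embed the field in $\C$. In both cases the image is not relatively compact in $\GL_N$ of a local field. That group acts properly on a symmetric space or an extended building of dimension at most $N^2$, which contradicts Theorem \ref{main}.
\end{proof}

\begin{remark}
Some condition on the level is necessary in Theorem \ref{main}, since other congruence subgroups of the same groups have positive first Betti number \cite{LM}, \cite{RV}. The action on $\HH^n$ shows that the exponent $\frac14$ cannot be raised beyond $1$, and we do not know its best value. Our argument says nothing about even dimensions, where the quaternionic construction is not available.
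\end{remark}

\end{document}
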